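\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\D}{\mathcal D}
\newcommand{\Dp}{{}^p\mathcal D}
\newcommand{\bs}{\backslash}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Artin vanishing on locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a perverse sheaf on a locally symmetric variety of dimension $n$ and rational rank $r$ has no cohomology in degrees greater than $n-r$. The coefficients are arbitrary, and the bound is attained.
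\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the degrees in which constructible sheaves, with integral or torsion coefficients, can have cohomology on an arithmetic quotient $X=\Gamma\bs D$ of a bounded symmetric domain. Let $n$ be the dimension of $X$ and $r$ its $\Q$--rank. We prove in \ref{main} that every constructible sheaf of abelian groups $\mc F$ on $X$ satisfies
$$
H^k(X,\mc F)=0\quad\text{for } k>\dim\Supp\mc F+n-r,
$$
and in \ref{sharp} that $n-r$ cannot be lowered for any ring of coefficients. In the terminology of Looijenga \cite[\S 1]{Lo}, the cohomological excess of $X$ is $n-r$. For the moduli space $\mc A_g$ of principally polarized abelian varieties it is $g(g-1)/2$. We deduce a bound for the homotopy dimension of every subvariety of $X$ (\ref{homotopy}) and an integral Lefschetz theorem at infinity (\ref{lefschetz}). The same proof gives a Hartogs theorem for all holomorphic vector bundles (\ref{hartogs}).

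An affine variety has excess $0$ by Artin's theorem \cite[4.1.1]{BBD}, and a complete variety has excess equal to its dimension. For locally constant $\mc F$ the vanishing above is due to Borel and Serre \cite[11.4]{BS}. For general $\mc F$ the existing method is to stratify $X$ by affine varieties \cite{RV}. For $\mc A_g$ this has been done with the expected number of strata, as far as we know, only when $g\leq 4$ (see \cite{At}). One consequence of the bound, that a compact subvariety of $\mc A_g$ has codimension at least $g$, is a theorem of van der Geer \cite{vdG}, and the optimal statement about compact subvarieties is in \cite{GMST}. The parallel problem for algebraic coherent sheaves is posed for $\mc A_g$ in \cite[Open Problem 9]{Gr}. There the answer $n-r$ is predicted in \cite[Conjecture 1]{At} and \cite[1.2]{Fan}, and Fan proves the bound $n-2$ for Siegel varieties of genus at least $2$ \cite[1.1]{Fan}.

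Our proof is by descent and induction on $r$. The covers of $X$ attached to the rational boundary components form a simplicial space whose fibers over $X$ have the homotopy type of the Tits building, so that descent holds in a range of degrees. On each of these covers a horoball can be enlarged until it fills the space. Its boundary is foliated by copies of a smaller symmetric domain, to which the induction applies. The complexes met along the way are not constructible, and we replace perversity by a condition which makes sense for any complex (\ref{runge}). This condition is modeled on the theorem of Andreotti and Narasimhan on Runge pairs \cite{AN}, and our use of it in \ref{morse} is close to the cohomological proofs of the edge of the wedge theorem \cite[Chapter II]{KKK}. The concavity of the cusps, on which the argument ultimately rests, goes back to Andreotti--Grauert and Borel \cite{Bo70}.

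\begin{rem}
We make no assertion about algebraic coherent sheaves. A bound for their cohomological dimension would give \ref{main} for complex coefficients, by the Riemann--Hilbert correspondence. It would not give the case of torsion coefficients, or of local systems of infinite rank, which are needed for \ref{homotopy} and \ref{lefschetz}.
\end{rem}

Except in \ref{stack}, sheaves are sheaves of abelian groups for the classical topology. We call a sheaf \emph{constructible} (resp. \emph{analytically constructible}) if it is locally constant along an algebraic (resp. complex analytic) stratification. No finiteness is required of its stalks. For $A$ locally closed, $K_A$ is the restriction of $K$ to $A$ extended by zero. For $A'\subset A$ closed, $H^k(A,A';K)$ means $H^k(A,K_{A-A'})$. Pullbacks are often omitted from the notation.

\section{Runge complexes}

We begin with an observation which will be used several times.

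\begin{lem}\label{leray}
Let $f:A\to B$ be a continuous map of locally compact Hausdorff spaces and let $K\in \D^+(A)$. If $H^k_c(f^{-1}(b),K)=0$ for all $b\in B$ and all $k<a$, then $H^k_c(A,K)=0$ for $k<a$.
\end{lem}
\begin{proof}
By proper base change $Rf_!K$ is in $\D^{\geq a}(B)$.
\end{proof}

\begin{defn}\label{runge}
Let $M$ be a complex manifold. A complex $K\in \D^+(M)$ is \emph{Runge} if for every $p\geq 0$, every pair $Y'\subset Y$ of convex open subsets of $\C^p$ (with $Y'$ possibly empty), and every holomorphic immersion $f:Y\to M$ we have
$$
H^k_c(Y-Y',f^*K)=0\quad\text{for }k<p.
$$
\end{defn}

It is equivalent to ask, for all such data, that $H^k_c(Y,f^*K)=0$ for $k<p$ and that $H^p_c(Y',f^*K)\to H^p_c(Y,f^*K)$ be injective. The case $p=0$ shows that a Runge complex is in $\D^{\geq 0}$. The pullback of a Runge complex along a holomorphic immersion is Runge. Since $Y$ is simply connected, the condition can be checked on a covering space of $M$. By passage to the limit it suffices to check it for the pairs $(Y_0,Y_0\cap Y')$ with $Y_0$ convex, open and relatively compact in $Y$.

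Perverse sheaves give the first examples. Let $\Dp^{\geq 0}(M)$ be the category of bounded analytically constructible complexes $P$ such that $\mc H^j(i_S^!P)=0$ for every stratum $i_S:S\to M$ and every $j<-\dim S$. We need the following facts (see \cite[\S 10.3]{KS}, \cite[Chapters 5 and 6]{Sch} and \cite{GM}).
\begin{enumerate}
\item[(P1)] Restriction to the zero locus of a holomorphic function sends $\Dp^{\geq 0}$ into $\Dp^{\geq -1}$. Direct image along a finite holomorphic map preserves $\Dp^{\geq 0}$.
\item[(P2)] If $P\in\Dp^{\geq 0}$ is constructible along a Whitney stratification, its normal Morse datum $N_S$ along a stratum $S$ lies in degrees $\geq-\dim S$.
\item[(P3)] Let $\varphi$ be a stratified Morse function which is proper, bounded below, and has distinct critical values. Then $\RG_c(\{\varphi<t\},P)$ changes only when $t$ passes a critical value. If the critical point lies in $S$, the cone of the change is $N_S[-\mu]$, where $\mu$ is the number of positive eigenvalues of the real Hessian of $\varphi|_S$.
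\end{enumerate}

\begin{prop}\label{perverse}
If $M$ has dimension $m$ and $P\in\Dp^{\geq 0}(M)$, then $P[-m]$ is Runge.
\end{prop}
\begin{proof}
Let $f$, $Y$ and $Y'$ be as in \ref{runge}. By (P1) the complex $P':=f^*P[p-m]$ is in $\Dp^{\geq 0}(Y)$. We must show that $H^k_c(Y,P')=0$ for $k<0$ and that $H^0_c(Y',P')\to H^0_c(Y,P')$ is injective.

Any class in $H^0_c(Y',P')$ comes from the interior of a compact convex set $C\subset Y'$. By \cite[2.6.11]{Ho} there is a smooth strictly plurisubharmonic exhaustion function $\varphi$ on $Y$ which is negative on $C$ and positive outside $Y'$. After a small perturbation we may assume that $\varphi$ is as in (P3) and that $0$ is not a critical value. The Levi form of $\varphi|_S$ is positive definite, so $\mu\geq\dim S$ at every critical point. By (P2) all the cones in (P3) lie in degrees $\geq 0$. Hence $H^k_c(Y,P')=0$ for $k<0$, and $H^0_c(\{\varphi<0\},P')\to H^0_c(Y,P')$ is injective. As $C\subset\{\varphi<0\}\subset Y'$, the proposition follows.
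\end{proof}

\begin{lem}\label{support}
Let $\Omega\subset\C^p$ be convex and open, let $B$ be an open ball in a Euclidean space, and let $K\in\D^+(\Omega\times B)$ be a complex whose restriction to each $\Omega\times\{b\}$ is Runge. If $C'\subset C$ are compact convex subsets of $\Omega$, then $H^k_{C\times B}(\Omega\times B,K)=0$ for $k<p$, and
$$
H^p_{C'\times B}(\Omega\times B,K)\to H^p_{C\times B}(\Omega\times B,K)
$$
is injective.
\end{lem}
\begin{proof}
For large $j$ let $C_j$ and $C'_j$ be the open $1/j$--neighborhoods of $C$ and $C'$, and let $\pi$ be the projection to $B$. The stalk of $R\pi_*(K_{C_j\times B})$ at $b$ is $\RG_c(C_j\times\{b\},K)$. So this complex is in $\D^{\geq p}$, and $R^p\pi_*(K_{C'_j\times B})\to R^p\pi_*(K_{C_j\times B})$ is injective. Both assertions therefore hold with $H^k(\Omega\times B,K_{C_j\times B})$ in place of $H^k_{C\times B}(\Omega\times B,K)$. The natural maps
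$$
\RG_{\overline C_{j+1}\times B}K\to K_{C_j\times B}\to\RG_{\overline C_j\times B}K
$$
identify these groups, as a pro--system in $j$, with the groups $H^k_{\overline C_j\times B}(\Omega\times B,K)$. Since $C=\bigcap\overline C_j$, the Milnor exact sequence shows that $H^k_{C\times B}(\Omega\times B,K)$ is zero for $k<p$ and is $\varprojlim H^p(\Omega\times B,K_{C_j\times B})$ for $k=p$. The same holds for $C'$, and $\varprojlim$ preserves injections.
\end{proof}

The next result provides the gain of one degree at each step of our induction.

\begin{prop}\label{morse}
Let $V$ be a complex manifold whose universal cover is a domain in $\C^m$, let $\Delta\subset\C$ be an open disc, and let $z_0$ be an extreme point of a compact convex set $Q\subset\Delta$. If $K$ is a Runge complex on $V\times\Delta$ and
$$
K_0:=(\RG_{V\times Q}K)|_{V\times\{z_0\}},
$$
then $K_0[1]$ is a Runge complex on $V$.
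\end{prop}
\begin{proof}
We may assume that $V\subset\C^m$. Let $f:Y\to V$ and $Y'\subset Y\subset\C^p$ be as in \ref{runge}, with $f(Y)$ relatively compact in $V$. For a small open ball $B\subset\C^m$ around $0$ consider
$$
g:Y\times\Delta\times B\to V\times\Delta,\qquad (y,z,b)\mapsto(f(y)+b,z).
$$
For fixed $b$ this is a holomorphic immersion, so \ref{support} applies to $g^*K$ with $\Omega=Y\times\Delta\subset\C^{p+1}$. Since $g$ is a submersion, the complex $E:=\RG_{Y\times Q\times B}(g^*K)$ is equal to $g^*\RG_{V\times Q}K$. In particular its restriction to $Y\times\{z_0\}\times\{0\}$ is $f^*K_0$.

Put
$$
A:=Y\times Q,\qquad A':=A-\big((Y-Y')\times\{z_0\}\big).
$$
The set $A'$ is open in $A$, and it is convex because $z_0$ is an extreme point. We claim that
\begin{equation}\label{colimit}
H^k_c(A'\times\{0\},E)=\varinjlim_{C,\,B}H^k_{C\times B}(Y\times\Delta\times B,g^*K),
\end{equation}
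where $C$ runs through the compact convex subsets of $A'$ and $B$ shrinks to $0$. Indeed by proper base change the left side is the limit of the groups $H^k(Y\times\Delta\times B,E_{A_0\times B})$, with $A_0$ open and relatively compact in $A'$. Every such $A_0$ lies in some $C$ and every $C$ lies in some $A_0$. For $A_0\subset C\subset A_1$ there are natural maps
$$
E_{A_0\times B}\to\RG_{C\times B}E=\RG_{C\times B}(g^*K)\to E_{A_1\times B},
$$
because $E$ is supported on $A\times B$. This proves (\ref{colimit}), and the same formula holds for $A$.

It now follows from \ref{support} that $H^k_c(A'\times\{0\},E)$ and $H^k_c(A\times\{0\},E)$ vanish for $k\leq p$, and that the first injects into the second for $k=p+1$. Hence $H^k_c(Y-Y',f^*K_0)=0$ for $k\leq p$.
\end{proof}

\section{Review of rational boundary components}

Let $G$ be a connected adjoint semisimple group over $\Q$ whose symmetric space $D$ is a bounded symmetric domain (possibly a point). Let $\Gamma\subset G(\Q)\cap G(\R)^+$ be an arithmetic subgroup, and put $X=\Gamma\bs D$, $n=\dim_\C D$ and $r=\operatorname{rank}_\Q G$. By \cite{BB} the space $X$ is a quasi--projective variety. It is smooth if $\Gamma$ is neat, and $\Gamma$ always has a neat subgroup of finite index \cite[\S 17]{Bo69}.

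Write $G=\prod G_i$ with $G_i$ simple over $\Q$ of $\Q$--rank $r_i$. If $r_i>0$ the relative root system of $G_i$ is of type $C$ or $BC$ \cite[2.9]{BB}, with roots $\pm\epsilon_a\pm\epsilon_b$ ($a\neq b$), $\pm2\epsilon_a$ and possibly $\pm\epsilon_a$. For $1\leq j\leq r_i$ let $\lambda_j$ be the sum of the coroots of $2\epsilon_1,\dots,2\epsilon_j$. It defines a maximal $\Q$--parabolic subgroup of $G_i$, whose conjugates are said to be of \emph{type $j$}. The center of its unipotent radical is the part of weight $2$ for $\lambda_j$.

The Tits building of $G_i$ is the flag complex of a polar space \cite[7.2--7.4]{Ti}. The subspaces of projective dimension $j-1$ are the parabolic subgroups of type $j$, and any $m$ pairwise collinear points lie in a unique smallest subspace, which is of type at most $m$. (If $r_i=1$, distinct points are never collinear.)

A \emph{point} of $G$ is a point of one of these polar spaces. We agree that a point is collinear with itself and with all the points of the other factors. Let $\mc K$ be the simplicial complex whose simplices are the finite nonempty sets of pairwise collinear points.

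\begin{lem}\label{connected}
The reduced homology of $\mc K$ vanishes in degrees $<r-1$.
\end{lem}
\begin{proof}
The complex $\mc K$ is the join of the complexes attached to the factors with $r_i>0$, so we may assume $G$ simple. Sending a simplex to its span is an order preserving map to the poset of nonempty subspaces. The simplices whose span lies in a given subspace are all the finite nonempty sets of points of that subspace, and these form a contractible poset. By \cite[1.6]{Qu} the complex $\mc K$ is homotopy equivalent to the building, which is a wedge of $(r-1)$--spheres by the Solomon--Tits theorem.
\end{proof}

For a simplex $S$ let $P=P_S$ be the product over $i$ of the parabolic subgroups spanned by the points of $S$ belonging to $G_i$ (we take $G_i$ itself if there are none). Let $m(S)$ be the sum of their types, so that
$$
1\leq m(S)\leq|S|.
$$
Let $W$ be the unipotent radical of $P$, let $U=U_S$ be the center of $W$, written additively, and let $H$ be the centralizer of $U$ in $P$. For $v\in S$ we have $U_v\subset U_S$, since the root $2\epsilon_1$ has weight $2$ for every $\lambda_j$. The group $P$ is the normalizer of a rational boundary component $F$ of $D$. The realization of $D$ as a Siegel domain over $F$ has the following properties (see \cite[III.3--III.4]{AMRT} and \cite[\S 3]{BB}).
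\begin{enumerate}
\item[(S1)] There are a homogeneous self--adjoint open cone $C\subset U(\R)$ and a diffeomorphism $D\simeq W(\R)\times F\times C$, under which $P(\R)\cap G(\R)^+$ acts on each factor separately. The action on $C$ is by conjugation. The group $W(\R)$ acts by left translation on the first factor and trivially on the others. The projection $\pi:D\to F$ is holomorphic and the slices $\{w\}\times F\times\{y\}$ are complex submanifolds. We write $\Phi$ for the projection to $C$.
\item[(S2)] The group $H(\R)^+$ is transitive on the fibers of $\Phi$. The group $\Gamma\cap H$ acts on $F$ through an arithmetic subgroup $\Gamma_F$ of an adjoint group of $\Q$--rank $r-m(S)$ with symmetric space $F$. If $\Gamma$ is neat, so is $\Gamma_F$.
\item[(S3)] The group $U(\C)$ acts freely and holomorphically on the open subset $U(\C)\cdot D$ of the compact dual, commuting with $\Gamma\cap H$. The maps $\pi$ and $\Phi$ extend to this set, the latter with values in $U(\R)$. They satisfy $\pi(x+u)=\pi(x)$, $\Phi(x+u)=\Phi(x)+\operatorname{Im}u$ and $D=\Phi^{-1}(C)$.
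\end{enumerate}

Fix a $\Gamma$--stable lattice $\mathfrak g_\Z$ in the Lie algebra of $G$ on which the Killing form $\kappa$ is integral. Each $x\in D$ defines a Cartan involution $\theta_x$, hence a scalar product $-\kappa(a,\theta_xb)$ and a norm $\|\cdot\|_x$ on the exterior algebra of $\mathfrak g_\R$. For a point $v$ let $w_v$ be a generator of the top exterior power of $\operatorname{Lie}(U_v)\cap\mathfrak g_\Z$, and set
$$
\ell_v(x):=\|w_v\|_x,\qquad B_v(t):=\{x\in D\mid\ell_v(x)\leq t\}.
$$
The sets $B_v(t)$ are closed horoballs, and $\gamma B_v(t)=B_{\gamma v}(t)$ for $\gamma\in\Gamma$.

\begin{lem}\label{lengths}
{\rm (i)} For each $t$ the family of the sets $B_v(t)$ is locally finite.

\noindent{\rm (ii)} If $u$ and $v$ are not collinear, then $\ell_u\ell_v\geq1$ on $D$.

\noindent{\rm (iii)} For $s>0$, the set of $x$ with $\ell_v(x)\geq s$ for all $v$ has compact image in $X$.

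\noindent{\rm (iv)} If $v\in S$, then $\ell_v$ factors through $\Phi:D\to C$, and is homogeneous of degree $-\dim U_v$ on $C$.
\end{lem}
\begin{proof}
Statement (i) holds because $w_v$ lies in a lattice and determines $v$, which is the normalizer of $U_v$ in its factor $G_i$.

For (ii), choose an apartment containing $u$ and $v$. As they are not collinear, the Lie algebras of $U_u$ and $U_v$ are the root spaces of two opposite roots $\pm2\epsilon_a$. These are in perfect duality under $\kappa$. So $\kappa(w_u,w_v)$ is a nonzero integer, and its absolute value is at most $\ell_u\ell_v$ by the Cauchy--Schwarz inequality.

For (iii) we use reduction theory \cite[\S\S 13, 15]{Bo69}. Every element of $D$ is $\Gamma$--equivalent to one of the form $\xi pax_0$. Here $x_0$ is a base point, $\xi$ lies in a finite subset of $G(\Q)$, $p$ lies in a compact subset of the standard minimal $\Q$--parabolic subgroup, and $a$ is a positive element of its split torus on which the simple roots are bounded below. Let $v_i$ be the standard point of $G_i$ and $\beta_i=2\epsilon_1$ its highest root. Then $\ell_{\xi v_i}(\xi pax_0)$ is at most a constant times $\beta_i(a)^{-\dim U_{v_i}}$. A lower bound on all the $\ell_v$ thus bounds all the $\beta_i(a)$ from above, and this confines $a$ to a compact set.

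In (iv), the group $H$ fixes $w_v$ because $U_v\subset U$, so $\ell_v$ factors through $\Phi$ by (S2). If $\lambda$ is the cocharacter defining $P$, then $\lambda(t)$ multiplies $\Phi$ by $t^2$ and $\ell_v$ by $t^{-2\dim U_v}$.
\end{proof}

\section{The vanishing theorem for Runge complexes}

Assume in this section that $\Gamma$ is neat. For $0<s<1$ put
$$
X_s^\infty:=\Gamma\bs\bigcup_vB_v(s),\qquad X_s:=X-X_s^\infty.
$$
By \ref{lengths} the sets $X_s$ are open and relatively compact in $X$, and they exhaust $X$ as $s\to0$.

\begin{thm}\label{key}
Let $K$ be a Runge complex on $X$. Then for $0<s<1$ and $k<r$ we have
$$
H^k_c(X_s^\infty,K)=0,\qquad H^k_c(X_s,K)=0,\qquad H^k_c(X,K)=0.
$$
\end{thm}

Note that the first equality implies that $H^r_c(X_s,K)\to H^r_c(X,K)$ is injective.

The proof is by induction on $r$ and takes up the rest of the section. For $r=0$ the theorem holds because $K\in\D^{\geq0}$. So suppose that $r>0$ and that \ref{key} is known for all neat quotients of smaller $\Q$--rank. Let $\HH$ be the upper half plane and $I=i[1,\infty)\subset\HH$.

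\begin{lem}\label{ray}
Let $X'$ be a neat quotient of $\Q$--rank $r'<r$, and let $L$ be a Runge complex on $X'\times\HH$. Then $H^k_c(X'\times I,L)=0$ for $k\leq r'$.
\end{lem}
\begin{proof}
Let $q$ be the projection to $\HH$ and put $L_s:=L_{X'_s\times\HH}$. By the induction hypothesis applied to the fibers of $q$, the complexes $Rq_!L$ and $Rq_!L_s$ are in $\D^{\geq r'}$, and the sheaves $\mc G_s:=R^{r'}q_!L_s$ are subsheaves of $\mc G:=R^{r'}q_!L$ with union $\mc G$. It remains to see that $\mc G|_I$ has no nonzero section with compact support. As $I$ is connected and not compact, it suffices to show that every local section $\sigma$ of $\mc G$ has open support.

Suppose that $\Supp\sigma$ is not open. Choose $a\notin\Supp\sigma$ close to a boundary point of $\Supp\sigma$, and let $z_0$ be a point of $\Supp\sigma$ nearest to $a$. In the coordinate $\zeta=1/(z-a)$, the support of $\sigma$ lies in a closed disc having $z_0$ on its boundary. Still in this coordinate, let $\Delta$ be an open disc centered at $z_0$, so small that $\sigma|_\Delta$ is a section of some $\mc G_s$. Let $Q\subset\Delta$ be the intersection of the closed disc just mentioned with a smaller closed disc centered at $z_0$. Then $Q$ is compact and convex, $z_0$ is an extreme point of $Q$, and $\sigma$ is supported in $Q$ near $z_0$.

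Since $\mc G_s$ is the lowest cohomology sheaf of $Rq_!L_s$, the germ $\sigma_{z_0}$ lifts to $\mc H^{r'}(\RG_QRq_!L_s)_{z_0}$. The map $q$ is proper on the support of $L_s$, so that
$$
\RG_QRq_!L_s=Rq_!\RG_{X'\times Q}L_s .
$$
Therefore $\sigma_{z_0}$ is in the image of the composite
$$
H^{r'}_c(X'\times\{z_0\},\RG_{X'\times Q}L_s)\to H^{r'}_c(X',L_0)\to H^{r'}_c(X'\times\{z_0\},L)=\mc G_{z_0},
$$
where $L_0$ is the restriction of $\RG_{X'\times Q}L$ to $X'\times\{z_0\}$. By \ref{morse} the complex $L_0[1]$ is Runge. The middle group is $H^{r'-1}_c(X',L_0[1])$, which is zero by the induction hypothesis. So $\sigma_{z_0}=0$, contradicting $z_0\in\Supp\sigma$.
\end{proof}

For a finite set of points $S$, let $\Gamma_S\subset\Gamma$ be the subgroup fixing each element of $S$.

\begin{lem}\label{horoball}
Let $S$ be a simplex, let $t_v>0$ for $v\in S$, and put $B=\bigcap_{v\in S}B_v(t_v)$. Then $H^k_c(\Gamma_S\bs B,K)=0$ for $k\leq r-|S|$.
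\end{lem}
\begin{proof}
We use the notation of (S1)--(S3), and put $\Gamma_H=\Gamma\cap H$. We have $\Gamma_H\subset\Gamma_S\subset P$. The quotient $\Gamma_S/\Gamma_H$ is a group of automorphisms of $C$ which preserves a lattice in $U(\R)$, and it is torsion free because $\Gamma$ is neat. It therefore acts freely and properly on the space of rays $C/\R_{>0}$. By \ref{lengths} (iv), each fiber of
$$
\Gamma_S\bs B\to(\Gamma_S/\Gamma_H)\bs C/\R_{>0}
$$
has the form $\Gamma_H\bs\Phi^{-1}([1,\infty)y)$ for some $y\in C$. By \ref{leray} it is enough to prove the vanishing for such a fiber.

Put
$$
\Sigma:=\Gamma_H\bs\Phi^{-1}(y)=\Gamma_H\bs(W(\R)\times F),\qquad X':=\Gamma_F\bs F.
$$
Let $N$ be the quotient of $W(\R)$ by the kernel of $\Gamma_H\to\Gamma_F$. This kernel contains the lattice $\Gamma\cap W$, so $N$ is compact. The pullback of $\pi:\Sigma\to X'$ to $F$ is the projection $N\times F\to F$, and in particular $\pi$ is proper. By (S3) there is a map
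$$
e:\Sigma\times\HH\to\Gamma_H\bs D,\qquad(x,z)\mapsto x+(z-i)y,
$$
which identifies $\Sigma\times I$ with our fiber. Define $L:=R(\pi\times\mathrm{id})_*e^*K$, a complex on $X'\times\HH$.

We claim that $L$ is Runge. Let $f:Y\to X'\times\HH$ and $Y'\subset Y\subset\C^p$ be as in \ref{runge}, and lift $f$ to $F\times\HH$. Proper base change gives
$$
H^k_c(Y-Y',f^*L)=H^k_c(N\times(Y-Y'),K).
$$
For fixed $w\in W(\R)$, the map $(\tau,z)\mapsto(w,\tau,y)+(z-i)y$ is a holomorphic immersion $F\times\HH\to D$ by (S1) and (S3). So the map $N\times Y\to X$ is a holomorphic immersion on each fiber over $N$. Since $K$ is Runge, \ref{leray} applied to the projection to $N$ shows that the group above is zero for $k<p$.

We may now apply \ref{ray} with $r'=r-m(S)$. It shows that $H^k_c(\Sigma\times I,K)=H^k_c(X'\times I,L)$ vanishes for $k\leq r-m(S)$, and $m(S)\leq|S|$.
\end{proof}

Fix $s$ for the remainder of the proof. If $S$ is a simplex or is empty, let $T_S\subset D$ be the union of the horoballs $B_u(s)$, where $u$ runs through the points collinear with every element of $S$. It is closed and stable under $\Gamma_S$. Put $B_S(t)=\bigcap_{v\in S}B_v(t)$, so that $B_\emptyset(t)=D$.

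\begin{lem}\label{star}
{\rm (i)} We have $H^k_c(\Gamma_S\bs(B_S(t)\cap T_S),K)=0$ for $k<r-|S|$.

\noindent{\rm (ii)} If $S$ is not empty, then $H^k(\Gamma_S\bs D,\Gamma_S\bs T_S;K)=0$ for $k\leq r-|S|$.
\end{lem}
\begin{proof}
The sets $B_S(t)\cap B_u(s)$ form a locally finite closed covering of $B_S(t)\cap T_S$, which is permuted by $\Gamma_S$. Its \v Cech resolution gives a spectral sequence converging to the groups in (i). The term $E_1^{p,q}$ is the direct sum, over the $\Gamma_S$--orbits of tuples $(u_0,\dots,u_p)$, of the groups
$$
H^q_c\big(\Gamma_{S'}\bs(B_S(t)\cap B_{u_0}(s)\cap\dots\cap B_{u_p}(s)),K\big),\qquad S'=S\cup\{u_0,\dots,u_p\}.
$$
Since $s<1$, it follows from \ref{lengths} (ii) that the intersection is empty unless the $u_j$ are pairwise collinear. In that case $S'$ is a simplex with at most $|S|+p+1$ elements. By \ref{horoball} we have $E_1^{p,q}=0$ for $p+q<r-|S|$, which proves (i).

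For (ii) we first show that $\Gamma_S\bs(B_S(t)-T_S)$ is relatively compact in $\Gamma_S\bs B_S(t)$. Let $x\in B_S(t)-T_S$ and let $u$ be any point. If $u$ is collinear with all of $S$ then $\ell_u(x)>s$, and otherwise $\ell_u(x)\geq1/t$ by \ref{lengths} (ii). So by \ref{lengths} (iii) the image of $B_S(t)-T_S$ in $X$ is relatively compact. The map $\Gamma_S\bs B_S(t)\to X$ is proper by \ref{lengths} (i), and the assertion follows. We obtain
$$
H^k\big(\Gamma_S\bs B_S(t),\Gamma_S\bs(B_S(t)\cap T_S);K\big)=H^k_c\big(\Gamma_S\bs(B_S(t)-T_S),K\big).
$$
By (i) and \ref{horoball} the right side is zero for $k\leq r-|S|$. Now let $t\to\infty$. Each $B_S(t)$ lies in the interior of the later ones and their union is $D$, so (ii) follows from the Milnor exact sequence.
\end{proof}

\begin{proof}[Proof of \ref{key}]
The statement about $X_s^\infty$ is the case $S=\emptyset$ of \ref{star} (i). The statement about $X$ follows from the other two, so it remains to treat $X_s$.

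Let $\mc K_p$ be the set of $(p+1)$--tuples of pairwise collinear points, repetitions being allowed. These sets form a simplicial set with the same homology as $\mc K$. We write $S(\mathbf v)$ for the simplex underlying a tuple $\mathbf v$. Define simplicial spaces $\mathsf B_\bullet\subset\mathsf T_\bullet\subset\mathsf X_\bullet$ by
\begin{align*}
\mathsf X_p&:=\Gamma\bs(D\times\mc K_p),\\
\mathsf T_p&:=\Gamma\bs\{(x,\mathbf v)\mid x\in T_{S(\mathbf v)}\},\\
\mathsf B_p&:=\Gamma\bs\{(x,\mathbf v)\mid x\in B_{S(\mathbf v)}(s)\}.
\end{align*}
The face maps preserve these subspaces because $T_S$ and $B_S(s)$ grow when $S$ shrinks. The first space is augmented to $X$, and the other two to $X_s^\infty$. Call a morphism of complexes \emph{good} if its cone lies in degrees $\geq r-1$. This means that it is bijective on $H^k$ for $k\leq r-2$ and injective for $k=r-1$.

The map $\RG(X,K)\to\RG(\mathsf X_\bullet,K)$ is good. Indeed over a small open set $V\subset X$ the augmentation $\epsilon:\mathsf X_\bullet\to X$ is the projection $V\times\mc K_\bullet\to V$, and
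$$
\RG(V\times\mc K_\bullet,K)=R\Hom(C_*(\mc K),\RG(V,K)).
$$
Since $K\in\D^{\geq0}$, it follows from \ref{connected} that the cone of $K\to R\epsilon_*\epsilon^*K$ is in $\D^{\geq r-1}$.

The map $\RG(\mathsf X_\bullet,K)\to\RG(\mathsf T_\bullet,K)$ is also good. Indeed $H^q(\mathsf X_p,\mathsf T_p;K)$ is a product of groups $H^q(\Gamma_S\bs D,\Gamma_S\bs T_S;K)$ with $1\leq|S|\leq p+1$. By \ref{star} (ii) it vanishes for $p+q<r$.

The composite of these two maps is therefore good. It can also be written as
$$
\RG(X,K)\xrightarrow{\ \alpha\ }\RG(X_s^\infty,K)\xrightarrow{\ \beta\ }\RG(\mathsf T_\bullet,K).
$$
By \ref{lengths} (ii), points whose horoballs $B_v(s)$ meet are collinear. So $\mathsf B_\bullet$ is the \v Cech nerve of the map $\mathsf B_0\to X_s^\infty$, which is surjective and, by \ref{lengths} (i), proper with finite fibers. Hence $\RG(X_s^\infty,K)\to\RG(\mathsf B_\bullet,K)$ is an isomorphism. It factors through $\beta$, so $\beta$ is injective on cohomology in every degree. Since $\beta\alpha$ is good, it follows that $\alpha$ is good. In other words $H^k(X,X_s^\infty;K)=0$ for $k<r$. This group is $H^k_c(X_s,K)$ because $X_s$ is relatively compact.
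\end{proof}

\section{The vanishing theorem for constructible sheaves}

From \ref{perverse} and \ref{key} we obtain the following.

\begin{thm}\label{compact}
Suppose $\Gamma$ is neat and let $P\in\Dp^{\geq0}(X)$ be analytically constructible. Then $H^k_c(X,P)=0$ and $H^k_c(X_s,P)=0$ for $k<r-n$ and $0<s<1$. \qed
\end{thm}

For the rest of this section $\Gamma$ is an arbitrary arithmetic subgroup.

\begin{thm}\label{main}
Let $\mc F$ be a constructible sheaf on $X$ whose support has dimension at most $d$. Then $H^k(X,\mc F)=0$ for $k>d+n-r$.
\end{thm}
\begin{proof}
Assume first that $\Gamma$ is neat, and put $\mc F^\vee:=R\mc Hom(\mc F,(\Q/\Z)_X[2n])$. Choose an algebraic Whitney stratification adapted to $\mc F$. Then $\mc F^\vee$ is constructible along it. For a stratum $S$ of dimension $e$, the complex $i_S^!\mc F^\vee$ is concentrated in degree $-2e$, and it is zero if $e>d$. So $\mc F^\vee[-d]\in\Dp^{\geq0}$, and \ref{compact} gives $H^{-k}_c(X,\mc F^\vee)=0$ for $k>d+n-r$.

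For a compact set $A\subset X$, Verdier duality gives
$$
H^{-k}_A(X,\mc F^\vee)=\Hom(H^k(A,\mc F),\Q/\Z).
$$
Let $A$ run through the sublevel sets of a semialgebraic exhaustion function. Such a function is topologically trivial near infinity, compatibly with the stratification, so $H^k(X,\mc F)=H^k(A,\mc F)$ for all large $A$. In the limit we get $H^{-k}_c(X,\mc F^\vee)=\Hom(H^k(X,\mc F),\Q/\Z)$, which proves the theorem in this case.

In general let $\pi:X'\to X$ be the finite surjection defined by a neat subgroup of finite index. Let $k$ be the largest integer such that $H^k(X,\mc F)\neq0$ for some constructible $\mc F$ with support of dimension $\leq d$. After filtering $\mc F$, we may assume that it is extended by zero from a locally closed subvariety over which $\pi$ is a topological covering. Summation over the fibers then gives a surjection $\pi_*\pi^*\mc F\to\mc F$. By the choice of $k$ its kernel has no $H^{k+1}$. Hence $H^k(X',\pi^*\mc F)\neq0$, and $k\leq d+n-r$.
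\end{proof}

\begin{cor}\label{amplitude}
If $P$ is a bounded constructible complex on $X$ with $\dim\Supp\mc H^j(P)\leq-j$ for all $j$, for example a perverse sheaf, then $H^k(X,P)=0$ for $k>n-r$.
\end{cor}
\begin{proof}
By \ref{main} we have $H^i(X,\mc H^j(P))=0$ for $i+j>n-r$.
\end{proof}

\begin{prop}\label{sharp}
There is a neat subgroup $\Gamma'\subset\Gamma$ of finite index such that, with $\pi:\Gamma'\bs D\to X$ the projection, $H^{2n-r}(X,\pi_*\Lambda)\neq0$ for every nonzero ring $\Lambda$. Thus the bounds in \ref{main} and \ref{amplitude} are attained, by $\pi_*\Lambda$ and $\pi_*\Lambda[n]$.
\end{prop}
\begin{proof}
For $r=0$ the quotient is compact and this is clear. For $r>0$, Borel--Serre duality \cite[11.4]{BS} identifies $H^{2n-r}(\Gamma'\bs D,\Lambda)$ with the $\Gamma'$--coinvariants of $\mathrm{St}\otimes\Lambda$, where $\mathrm{St}$ is the group of reduced top dimensional cycles of the building. Fix an apartment and a chamber $c$ in it. The chambers of the apartment are finitely many rational points of a flag variety, so they lie in distinct orbits of a small enough congruence subgroup $\Gamma'$ of $\Gamma$. Summing the coefficients of a cycle over the orbit of $c$ defines a $\Gamma'$--invariant map $\mathrm{St}\to\Z$, which takes the value $\pm1$ on the apartment. So the coinvariants surject onto $\Lambda$.
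\end{proof}

\begin{rem}\label{stack}
The same bounds hold for \'etale perverse sheaves on the Deligne--Mumford stack $\mc X=[\Gamma\bs D]$, with coefficients in $\Q_l$, or in $\mathbb F_l$ with $l$ prime to the orders of the stabilizers. The perverse $t$--structure on $\mc X$ is defined on a smooth cover and, for these coefficients, is self--dual \cite{LO}. Direct image to the coarse space $X$ is exact, so \ref{amplitude} and the comparison with the classical topology give $H^k(\mc X,P)=0$ for $k>n-r$. By duality $H^k_c(\mc X,P)=0$ for $k<r-n$.
\end{rem}

\section{Subvarieties}

The first application is a form of the Andreotti--Frankel theorem. It imposes no condition on singularities.

\begin{thm}\label{homotopy}
Let $Z$ be a variety of dimension $d$ with a finite morphism $f:Z\to X$, for instance a closed subvariety. Then $Z$ has the homotopy type of a CW complex of dimension at most $\max(3,d+n-r)$.
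\end{thm}
\begin{proof}
For every local system $\mc L$ of abelian groups on $Z$ the sheaf $f_*\mc L$ is constructible, so $H^k(Z,\mc L)=0$ for $k>d+n-r$ by \ref{main}. By Wall's theorem \cite{Wa}, a connected CW complex with no cohomology above degree $m\geq3$, for all local coefficients, is homotopy equivalent to a complex of dimension at most $m$.
\end{proof}

The second says that in low degrees a subvariety of small codimension has the cohomology of its part near the boundary.

\begin{thm}\label{lefschetz}
Suppose $\Gamma$ is neat. Let $f:Z\to X$ be a finite holomorphic map, where $Z$ is a local complete intersection of pure dimension $n-c$. Let $0<s<1$ and put $Z^\infty=f^{-1}(X_s^\infty)$.

\noindent{\rm (i)} For every local system $\mc L$ on $Z$ we have $H^k_c(Z,\mc L)=0$ for $k<r-c$. The restriction $H^k(Z,\mc L)\to H^k(Z^\infty,\mc L)$ is bijective for $k\leq r-c-2$ and injective for $k=r-c-1$.

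\noindent{\rm (ii)} If $Z$ is connected and $c\leq r-2$, then $Z^\infty$ is connected and $\pi_1(Z^\infty)\to\pi_1(Z)$ is surjective.
\end{thm}
\begin{proof}
By (P1) the complex $f_*\mc L[n-c]$ is in $\Dp^{\geq0}(X)$, so (i) follows from \ref{compact}. For (ii) let $p:\widetilde Z\to Z$ be the universal cover and take $\mc L=p_*\Z$. The set $Z^\infty$ is semianalytic, hence locally path connected, and (i) with $k=0$ says that $p^{-1}(Z^\infty)$ is connected.
\end{proof}

\section{Vector bundles}

Runge complexes need not be constructible, and \ref{key} also applies to sheaves of holomorphic sections.

\begin{thm}\label{hartogs}
Suppose $\Gamma$ is neat, and let $\mc E$ be the sheaf of sections of a holomorphic vector bundle on $X$. Then $H^k_c(X,\mc E)=0$ for $k<r$. For $0<s<1$ the restriction $H^k(X,\mc E)\to H^k(X_s^\infty,\mc E)$ is bijective for $k\leq r-2$ and injective for $k=r-1$.
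\end{thm}
\begin{proof}
By \ref{key} it suffices to show that $\mc E$ is Runge. Let $f$ and $Y$ be as in \ref{runge}, and lift $f$ to $D\subset\C^n$. As $Y$ is Stein and contractible, the normal sequence of $f$ splits and the normal bundle is trivial by the Oka--Grauert principle. After shrinking $Y$ we can therefore extend $f$ to a local biholomorphism $Y\times B\to D$, with $B$ a small ball around $0$ in $\C^{n-p}$. The pullback of $\mc E$ to $Y\times B$ is free, so we may assume it is $\mc O$. As in (\ref{colimit}) we have
$$
H^k_c(Y\times\{0\},\mc O)=\varinjlim_{C,\,B}H^k_{C\times B}(\C^p\times B,\mc O),
$$
with $C\subset Y$ compact and convex, and likewise for $Y'$. By Martineau's theorem with parameters (see \cite[Chapter II]{KKK}), the group $H^k_{C\times B}(\C^p\times B,\mc O)$ is zero for $k\neq p$, and for $k=p$ it is the space of holomorphic maps from $B$ to the dual $\mc O(C)'$ of the space of germs along $C$. For compact convex sets $C'\subset C$ the map $\mc O(C')'\to\mc O(C)'$ is injective, since polynomials are dense in $\mc O(C')$. Hence $\mc E$ is Runge.
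\end{proof}

\begin{thebibliography}{GMST}

\bibitem[AN]{AN} A. Andreotti and R. Narasimhan, \emph{A topological property of Runge pairs}, Ann. of Math. \textbf{76} (1962), 499--509.

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, 2nd ed., Cambridge University Press, 2010.

\bibitem[At]{At} A. Atyam, \emph{Affine stratification of $\mc A_4$}, arXiv:1312.5795.

\bibitem[BB]{BB} W. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966), 442--528.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bo69]{Bo69} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bo70]{Bo70} A. Borel, \emph{Pseudo-concavit\'e et groupes arithm\'etiques}, in Essays on topology and related topics, Springer, 1970, 70--84.

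\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem[Fan]{Fan} H. Fan, \emph{On the cohomological dimension of Siegel modular varieties and the modularity of formal Siegel modular forms}, arXiv:2511.00799.

\bibitem[vdG]{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in Moduli of curves and abelian varieties, Vieweg, 1999, 65--89.

\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Gr]{Gr} S. Grushevsky, \emph{Geometry of $\mc A_g$ and its compactifications}, arXiv:0711.0094.

\bibitem[GMST]{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, preprint, 2024.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

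\bibitem[KKK]{KKK} M. Kashiwara, T. Kawai and T. Kimura, \emph{Foundations of algebraic analysis}, Princeton University Press, 1986.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[LO]{LO} Y. Laszlo and M. Olsson, \emph{Perverse $t$-structure on Artin stacks}, Math. Z. \textbf{261} (2009), 737--748.

\bibitem[Lo]{Lo} E. Looijenga, \emph{Cohomological amplitude for constructible sheaves on moduli spaces of curves}, arXiv:1203.4548.

\bibitem[Qu]{Qu} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. \textbf{28} (1978), 101--128.

\bibitem[RV]{RV} M. Roth and R. Vakil, \emph{The affine stratification number and the moduli space of curves}, arXiv:math/0406384.

\bibitem[Sch]{Sch} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem[Ti]{Ti} J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. \textbf{386}, Springer, 1974.

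\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, I, Ann. of Math. \textbf{81} (1965), 56--69; II, Proc. Roy. Soc. London Ser. A \textbf{295} (1966), 129--139.

\end{thebibliography}

\end{document}
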